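\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\title{\bf Schottky Groups on Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a non-elementary group of automorphisms of a rational surface
whose Fatou set is nonempty. The group is defined over the reals, and it has a
Zariski dense minimal Cantor set carrying no invariant probability measure.
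Thus stiffness fails for non-elementary automorphism groups of projective
surfaces, even for measures that give no mass to algebraic curves.
\end{abstract}

\section{Introduction} \label{sec:intro}

The Fatou set of a group $\Gamma$ of automorphisms of a compact complex surface
is the largest open set on which $\Gamma$ is locally a normal family.
When $\Gamma$ is generated by one automorphism of positive entropy, many examples
with nonempty Fatou set are known. On rational surfaces, McMullen \cite{M} found
Siegel disks, Bedford--Kim \cite{BK} found rotation domains containing compact
curves, and Uehara \cite{U} prescribed the number of Siegel disks.
Recently Cao \cite{Cao} obtained Herman rings on projective K3 surfaces.

Much less is known when $\Gamma$ is {\it non-elementary}, that is, when it
contains a free group of rank two whose nontrivial elements all have positive
entropy. Groups with nonempty Fatou sets act on affine cubic surfaces
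(see Rebelo--Roeder \cite{RR}), but they do not extend to automorphism groups of
a compactification. To our knowledge, it has been open whether a non-elementary
group on a compact surface can have a Fatou point. We show that it can.

\begin{theorem} \label{thm:main1}
There are a smooth projective rational surface $X$ defined over $\R$ and a free
group $\Gamma$ of rank two of real automorphisms of $X$ such that
\begin{enumerate}
\item every element of $\Gamma \setminus \{\id\}$ has positive entropy, and
\item the Fatou set of $\Gamma$ contains an open ball $D \subset X(\C)$
whose images $f(D)$, $f \in \Gamma$, are pairwise disjoint.
\end{enumerate}
\end{theorem}

The group $\Gamma$ comes from a subgroup of the Cremona group generated by a
linear map of order three and a de Jonqui\`eres involution of high degree.

The same example settles a problem in random dynamics.
Let $\nu$ be a probability measure on a group $\Gamma \subset \Aut(X)$ whose
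support generates $\Gamma$. A probability measure $\mu$ on $X$ is
{\it $\nu$-stationary} if $\mu=\sum_f \nu(f) f_*\mu$. Following Furstenberg
\cite{F}, the action is called {\it stiff} if all stationary measures are invariant.
Cantat--Dujardin \cite{CD1} proved a stiffness theorem for real projective
surfaces. It says that if $\nu$ is finitely supported, and $\Gamma$ is
non-elementary and preserves a smooth area form on $X(\R)$, then every ergodic
stationary measure on $X(\R)$ is invariant or is carried by a proper invariant
subvariety. We refer to \cite{CD2} for a survey of this theory and its open problems.
An invariant smooth area form need not exist on a rational surface.
The groups of Blanc \cite{B} preserve, up to sign, a $2$-form with poles along a
cubic, and those of Lesieutre \cite{L} have no invariant curve at all.
As far as we know, it has been open whether the above dichotomy holds for all
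non-elementary groups, either on $X(\R)$ or on $X(\C)$.
The answer is negative in both cases.

\begin{theorem} \label{thm:main2}
The group $\Gamma$ in Theorem \ref{thm:main1} can be chosen to preserve a Cantor
set $\Lambda \subset X(\R)$ such that $\Lambda$ is Zariski dense in $X$, every
orbit in $\Lambda$ is dense in $\Lambda$, and no probability measure on $\Lambda$
is $\Gamma$-invariant. Moreover, for every probability measure $\nu$ on $\Gamma$
whose support generates $\Gamma$, there is an ergodic $\nu$-stationary measure on
$\Lambda$ which is not invariant and gives mass zero to every algebraic curve.
\end{theorem}

Our strategy is taken from Uehara \cite{U}. He works with birational maps built
from a M\"obius transformation in one variable whose coefficients have high degree
in the other variable. The desired dynamics is an open condition on the parameters,
and the orbits of all the indeterminacy points are closed up without leaving this
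open set. We carry this out for two generators at once.
In \cite{U} the orbits are closed up along an invariant cubic, which our groups
cannot have in the same way (see Remark \ref{rem:form}).
Its role is played by the following count. A de Jonqui\`eres involution with $2m$
simple base points depends on about $3m$ parameters, while only $8m/3$ equations
are needed for a given map of order three to permute these points.
We prove that the equations are independent near a finite group, and that the
spare parameters prescribe jets of the involution along given fibers.
With suitable jets, two elements of the group imitate the generators of a
classical Schottky group. The surface is produced by the implicit function theorem,
so it is not explicit, and we make no claim about the Fatou set of the full group
$\Aut(X)$.

Section \ref{sec:pre} reduces both theorems to a ping-pong condition.
We construct the surfaces in Section \ref{sec:inv} and verify the condition in
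Section \ref{sec:flow}. Two propositions stated in Section \ref{sec:inv} are proved
in Sections \ref{sec:pp1} and \ref{sec:pp2}.

\section{Preliminary} \label{sec:pre}

This section collects what we need on entropy, on birational maps preserving a
ruling, and on Schottky groups. All rational surfaces are smooth and projective,
and $\Aut(X)^0$ denotes the identity component of $\Aut(X)$.
We use the following known description of automorphisms of zero entropy.

\begin{proposition}[\cite{G, CF}; see also \cite{C}] \label{prop:zero}
If an automorphism of a complex rational surface $X$ has zero entropy, then some
positive iterate of it either belongs to $\Aut(X)^0$ or preserves every fiber of a
genus one fibration $X \to \PP^1$.
\end{proposition}

\begin{corollary} \label{cor:sink}
If $\Aut(X)^0$ is trivial, then every automorphism of $X$ with an attracting fixed
point has positive entropy.
\end{corollary}

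\begin{proof}
No positive iterate is the identity. A holomorphic map $X \to \PP^1$ invariant under
an iterate is constant on the basin of the fixed point, and hence constant.
\end{proof}

Next we give two conditions under which a fiberwise M\"obius transformation becomes
regular. Let $\Delta \subset \C$ be a small disk centered at $a$, and let $m(x)$ be a
holomorphic $2 \times 2$ matrix on $\Delta$, invertible for $x \neq a$.
It defines a bimeromorphic map $f(x,y)=(x,m(x) \cdot y)$ of $\Delta \times \PP^1$.

\begin{lemma} \label{lem:lift}
\begin{enumerate}
\item Suppose that $\mathrm{Tr}\, m \equiv 0$ and that $\det m$ has a simple zero at $a$.
Then $f$ lifts to an automorphism of the blowup of the point $(a,\ker m(a))$.
\item Suppose that $m$ is congruent to the identity matrix modulo $(x-a)^M$, where
$M \ge 1$. Then $f$ lifts to an automorphism of the blowup of any coherent ideal
sheaf containing $(x-a)^M$.
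\end{enumerate}
\end{lemma}

\begin{proof}
(1) The matrix $m(a)$ is nilpotent, and it is nonzero because the zero of
$d:=-\det m$ is simple. Hence there is a vector $v$ such that $v$ and $m(x)v$ form a
basis for $x$ near $a$. Since $m^2=d \cdot I$, in this basis $f$ takes the form
$(x,y) \mapsto (x,d(x)/y)$, and the kernel is $y=0$. The blowup is the surface
$\{yy'=d(x)\} \subset \Delta \times \PP^1 \times \PP^1$, on which $f$ exchanges $y$ and $y'$.

(2) The map $f$ is an automorphism of $\Delta \times \PP^1$ inducing the identity on the
subspace defined by $(x-a)^M$. So it preserves the ideal sheaf.
\end{proof}

Now let $X$ be a rational surface defined over $\R$. A {\it real chart} is a
holomorphic chart of $X(\C)$ that commutes with complex conjugation.

\begin{definition} \label{def:schottky}
Two real automorphisms $f_1,f_2$ of $X$ form a {\it Schottky pair} if some real
chart contains five disjoint closed balls of $\C^2$ with real centers, denoted by
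$B_0$ and $B_f$ for $f \in \Sigma:=\{f_1^{\pm 1},f_2^{\pm 1}\}$, with the following
properties.
\begin{enumerate}
\item Each $f \in \Sigma$ maps the four balls other than $B_{f^{-1}}$ into the
interior of $B_f$, and satisfies $\|Df\| \le 1/2$ on them.
\item The derivative of $f_1$ at its fixed point in $B_{f_1}$ has no real eigenvalue.
\end{enumerate}
\end{definition}

\begin{proposition} \label{prop:schottky}
Assume that $\Aut(X)^0$ is trivial. Then the group $\Gamma$ generated by a Schottky
pair has all the properties stated in Theorems \ref{thm:main1} and \ref{thm:main2}.
\end{proposition}

\begin{proof}
We follow the classical ping-pong argument. Let $D$ be the interior of $B_0$.
A nonempty reduced word $c_1 \cdots c_k$ in $\Sigma$ maps $D$ into $B_{c_1}$.
Hence $\Gamma$ is free, the images of $D$ are disjoint, and $\Gamma$ is normal on $D$
by Montel's theorem. If the word is cyclically reduced, it contracts $B_{c_1}$ into
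its interior and so has an attracting fixed point. Every nontrivial element is
conjugate to such a word, and therefore has positive entropy by Corollary
\ref{cor:sink}. This gives the assertions of Theorem \ref{thm:main1}.

For an infinite reduced word $c_1c_2\cdots$, the compact sets
$c_1 \cdots c_{k-1}(B_{c_k})$ are nested, are invariant under conjugation, and have
diameter $O(2^{-k})$. So they shrink to a real point. The sets attached to distinct
words of the same length are disjoint. We thus get an equivariant homeomorphism
from the boundary of the free group onto a Cantor set $\Lambda \subset X(\R)$.
In particular, every orbit in $\Lambda$ is dense in $\Lambda$.
An invariant probability measure $\mu$ on $\Lambda$ would satisfy
$\mu(B_{f_i}) \ge 1-\mu(B_{f_i^{-1}})$ for $i=1,2$, and would have total mass at
least $2$. Hence there is none.

Suppose that the Zariski closure $C$ of $\Lambda$ is not $X$. The singular and
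isolated points of $C$ form a finite invariant set, which cannot meet $\Lambda$.
So $C$ is a smooth curve near the fixed point $p \in \Lambda \cap B_{f_1}$ of $f_1$.
Its tangent line at $p$ is invariant under $Df_1(p)$. This line is real, being a
limit of secants through points of $\Lambda$. This contradicts Definition
\ref{def:schottky} (2), and so $\Lambda$ is Zariski dense.

Finally, the $\nu$-stationary measures on $\Lambda$ form a nonempty compact convex
set. An extreme point $\mu$ is ergodic, and it is not invariant.
If $\mu$ had atoms, the relation $\mu(Y)=\sum_f \nu(f)\mu(f^{-1}Y)$ would show that
the finitely many atoms of maximal mass are permuted by $\Gamma$, which is impossible.
Hence distinct irreducible curves meet in a set of mass zero. If some curve had
positive mass, the same relation would show that the finitely many irreducible
curves of maximal mass are permuted by $\Gamma$. Their union would be a closed
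invariant set meeting $\Lambda$, and would therefore contain $\Lambda$.
This contradicts Zariski density.
\end{proof}

\section{Involutions Preserving a Ruling} \label{sec:inv}

In this section we deform a finite group into infinite groups of automorphisms.
Let $G$ be the group of the $24$ rotations of the cube $[-1,1]^3$.
It acts faithfully on $\PP^2$ and is generated by
\[
s(z_1,z_2,z_3)=(z_2,z_1,-z_3), \qquad b(z_1,z_2,z_3)=(z_2,z_3,z_1),
\]
which have orders $2$ and $3$. Let $e_0$ be the oriented edge from $(1,1,1)$ to
$(1,1,-1)$. We identify $g \in G$ with the oriented edge $g^{-1}(e_0)$.
Then $sg$ is the reverse of $g$, and $g,bg,b^2g$ are the three edges leaving one
vertex. The cosets $\{g,sg\}$ correspond to the $12$ unoriented edges $e$, and we fix
a representative $g_e$ of each.

A {\it cycle} with values in a vector space $E$ is a map $\psi : G \to E$ such that
\[
\psi(g)+\psi(sg)=0, \qquad \psi(g)+\psi(bg)+\psi(b^2g)=0 \qquad (g \in G).
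\]
These are the $1$-cycles of the edge graph of the cube, so they form a space of
dimension $(12-8+1)\dim E=5\dim E$.
We need a ruling preserved by $s$ whose images under $G$ are in general position.

\begin{proposition} \label{prop:coord}
There is a real birational map $(x,y) : \PP^2 \dashrightarrow \PP^1 \times \PP^1$ in
which $s(x,y)=(x,-y)$, such that all points $p$ of a nonempty $G$-invariant Zariski
open set $U \subset \PP^2$ have the following properties.
\begin{enumerate}
\item At each point of $Gp$, the functions $x,y$ are local coordinates and $y \neq 0$.
Each of $x$ and $y^2$ takes $12$ distinct values on $Gp$.
\item The $12$ covectors $d(x \circ g_e)_p$ are pairwise linearly independent.
\item If a cycle $\psi : G \to T_p^*\PP^2$ satisfies
$\psi(g) \in \C\, d(x \circ g)_p$ for all $g \in G$, then $\psi=0$.
\end{enumerate}
\end{proposition}

The proof is given in Section \ref{sec:pp1}.
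Consider the closure of the image of $p \mapsto ((x,y)(gp))_{g \in G}$ in
$(\PP^1 \times \PP^1)^G$, and let $S$ be the minimal resolution of its normalization.
Then $S$ is a real rational surface on which $G$ acts by automorphisms, and
$(x,y) : S \to \PP^1 \times \PP^1$ is a birational morphism. It is the blowup of an
ideal sheaf $\mathcal{I}$ whose zero set is finite. Let $A_0$ be the set of values of
$x$ on this zero set. After a real M\"obius change of $x$ and after shrinking $U$, we may
assume that $\infty \notin A_0$ and $x(U) \cap A_0=\emptyset$.
We regard $U$ as an open subset of $S$.
Fix $M \ge 3$ such that $\mathcal{I}$ contains $(x-a)^M$ near the fiber over each
$a \in A_0$. Fix also a real point $o \in U$, and put
\[
A:=A_0 \cup x(Go), \qquad W(x):=\prod_{a \in A}(x-a)^M \in \R[x], \qquad
\mathcal{J}:=\bigl(\C[x]/(W)\bigr)^2.
\]
A pair of rational functions without poles on $A$ has a class in $\mathcal{J}$,
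which we call its {\it jet}.

For $n \ge 1$, let $\mathcal{C}_n \subset U^n$ be the nonempty Zariski open set of
$q=(q_1,\dots,q_n)$ such that the $12n$ numbers $x(g_eq_i)$ are distinct and lie
outside $A$. Given $q \in \mathcal{C}_n$, we list the points $g_eq_i$ as
$p_1,\dots,p_{12n}$, so that
\[
Z:=Gq_1 \cup \dots \cup Gq_n=\{p_j,\ sp_j \mid 1 \le j \le 12n\}.
\]
We take parameters $(x_j,y_j,t_j)_{j=1}^{12n}$ close to the {\it base parameter}
$(x(p_j),y(p_j),0)_{j=1}^{12n}$, and define
\begin{equation} \label{eqn:ag}
\alpha(x):=\sum_{j} \frac{t_jy_j}{x-x_j}, \qquad
\gamma(x):=\sum_{j} \frac{t_j/y_j}{x-x_j},
\end{equation}
\begin{equation} \label{eqn:sigma}
\tau(x,y):=\Bigl(x,\frac{y+\alpha(x)}{1+\gamma(x)y}\Bigr), \qquad \sigma:=s \circ \tau.
\end{equation}
The matrix $\left(\begin{smallmatrix} -1 & -\alpha \\ \gamma & 1 \end{smallmatrix}\right)$
of $\sigma$ has trace zero, so $\sigma$ is an involution. It equals $s$ when $t=0$.
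Let $\alpha_j$ and $\gamma_j$ be the sums in (\ref{eqn:ag}) with the $j$-th term omitted,
and put $\eta_j:=\alpha_j-y_j^2\gamma_j$. At $t=0$, the system
\begin{equation} \label{eqn:base}
y^2+\eta_j(x)y-y_j^2=0, \qquad (x-x_j)(y+\alpha_j(x))+t_jy_j=0
\end{equation}
has the nondegenerate solutions $(x_j,\pm y_j)$. They continue to solutions
$P_j^{\pm}$ depending holomorphically on the parameters, and
\begin{equation} \label{eqn:first}
P_j^{\pm}=\Bigl(x_j \mp t_j,\ \pm y_j-\frac{\eta_j(x_j)}{2}\Bigr)+O(|t|^2).
\end{equation}

\begin{lemma} \label{lem:sigma}
For all parameters near the base parameter, $\sigma$ lifts to an automorphism of the
blowup $X$ of $S$ at the $24n$ points $P_j^{\pm}$. Moreover, $\Aut(X)^0$ is trivial.
\end{lemma}

\begin{proof}
Fix disjoint closed disks $\Delta_j$ centered at $x(p_j)$ and not meeting $A$.
Outside these disks, including at $x=\infty$, the functions $\alpha,\gamma$ are
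$O(|t|)$. So $\sigma$ is regular near every fiber over a point outside
$A_0 \cup \bigcup_j \Delta_j$.

Over $\Delta_j$, suppose first that $t_j=0$. Then $\sigma$ is an automorphism of
$\Delta_j \times \PP^1$, and $P_j^{\pm}=(x_j,y^{\pm})$ with
$y^++y^-=-\eta_j(x_j)$ and $y^+y^-=-y_j^2$. It follows that
$y^++y^-+\alpha(x_j)+\gamma(x_j)y^+y^-=0$. This says that $\sigma$ exchanges $P_j^+$
and $P_j^-$, so $\sigma$ lifts.

Suppose next that $t_j \neq 0$. Multiplying the matrix of $\sigma$ by $x-x_j$, we get
a holomorphic matrix $m$ on $\Delta_j$. Its determinant is close to $-(x-x(p_j))^2$,
and hence has exactly two zeros in $\Delta_j$, counted with multiplicity.
By (\ref{eqn:base}), both points $P_j^{\pm}$ satisfy
\[
x \neq x_j, \qquad y+\alpha(x)=0, \qquad 1+\gamma(x)y=0.
\]
Thus they are kernels of $m$. Their $y$-coordinates differ, and since $y=-\alpha(x)$,
so do their $x$-coordinates. Hence both zeros are simple, and Lemma \ref{lem:lift} (1)
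applies.

Over $A_0$ we use the following convention, which is part of the hypothesis of the
lemma: {\it the jet of $(\alpha,\gamma)$ vanishes modulo $(x-a)^M$ for every
$a \in A_0$.} Then $\tau$ lifts to $S$ near these fibers by Lemma \ref{lem:lift} (2),
and so does $\sigma=s \circ \tau$.

Finally, $\Aut(X)^0$ preserves every curve of negative self-intersection.
So it descends to a subgroup of $\mathrm{PGL}_2(\C) \times \mathrm{PGL}_2(\C)$ fixing
all $P_j^{\pm}$. Each of $x$ and $y$ takes at least three values on these points, and
therefore the subgroup is trivial.
\end{proof}

We call a jet {\it admissible} if it vanishes modulo $(x-a)^M$ for every $a \in A_0$.
Lemma \ref{lem:sigma} is asserted, and will be used, only for parameters with
admissible jet.

The map $b$ lifts to $X$ as soon as it permutes the points $P_j^{\pm}$.
We now linearize this condition. For a family $\varphi=(\varphi_p)$ of covectors at the
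points of a $G$-invariant subset of $U$, write $(g^*\varphi)_p:=\varphi_{gp} \circ Dg(p)$.
Let $\mathcal{F}_i$ be the space of families on $Gq_i$ satisfying
\begin{equation} \label{eqn:F}
\varphi+s^*\varphi=0, \qquad \varphi+b^*\varphi+(b^2)^*\varphi=0.
\end{equation}
The formula $\psi(g)=(g^*\varphi)_{q_i}$ identifies $\mathcal{F}_i$ with the space of
cycles with values in $T_{q_i}^*\PP^2$. Hence $\dim \mathcal{F}_i=10$.
Taking $(x_j,y_j)=(x(p_j),y(p_j))$, we define tangent vectors at $p_j$ by
\[
\mu_j(t):=2t_j\,\partial_x+\eta_j(x_j)\,\partial_y.
\]
They are linear in $t$, and by (\ref{eqn:first}) they are the first order parts of
$s(P_j^-)-P_j^+$. Let
\[
L_q : \C^{12n} \longrightarrow
\mathcal{F}_1^* \oplus \dots \oplus \mathcal{F}_n^* \oplus \mathcal{J}
\]
be the linear map whose $i$-th component sends $t$ to the functional
$\varphi \mapsto \sum_{p_j \in Gq_i} \varphi_{p_j}(\mu_j(t))$, and whose last component
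is the jet of $(\alpha,\gamma)$. Each orbit thus contributes $12$ unknowns and only
$10$ equations.

\begin{proposition} \label{prop:onto}
If $n$ is large enough, then $L_q$ is surjective for all $q$ in a nonempty Zariski
open subset of $\mathcal{C}_n$.
\end{proposition}

This is proved in Section \ref{sec:pp2}. It leads to the main result of this section.

\begin{proposition} \label{prop:close}
There is a neighborhood $\mathcal{N} \subset \C$ of $A$ with the following property.
For every sufficiently small real admissible $\theta \in \mathcal{J}$, there are real
rational functions $\alpha,\gamma$ and a blowup $X \to S$ of real points outside
$x^{-1}(\mathcal{N})$ such that
\begin{enumerate}
\item $(\alpha,\gamma)$ has jet $\theta$, and $\alpha,\gamma=O(|\theta|)$ uniformly on
$\mathcal{N}$;
\item $b$ and the involution $\sigma$ in (\ref{eqn:sigma}) lift to automorphisms of $X$,
and $\Aut(X)^0$ is trivial.
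\end{enumerate}
\end{proposition}

\begin{proof}
Real points are Zariski dense in $\mathcal{C}_n$, so we can fix a real $q$ for which
$L_q$ is surjective. Put $P(p_j):=P_j^+$ and $P(sp_j):=P_j^-$. Choose a point $p$ in each
of the $8n$ orbits of $b$ on $Z$. Let $R$ be the map from the parameters to $\C^{32n}$
whose components, in the coordinates $(x,y)$, are
\[
P(bp)-bP(p), \qquad P(b^2p)-b^2P(p).
\]
Let $J$ send the parameters to the jet of $(\alpha,\gamma)$. Both maps vanish at the
base parameter, and we claim that $(R,J)$ is a submersion there.

Take a linear form that kills the image of the differential. Its first part can be
written as $\sum_{p \in Z}\varphi_p(dP(p))$, where $\varphi$ is a family of covectors
on $Z$ that determines this part and satisfies the second equation in (\ref{eqn:F}).
Its second part is some $\lambda \in \mathcal{J}^*$.
On $\{t=0\}$ we have $J=0$ and $P_j^{\pm}=(x_j,\pm y_j)$. So differentiation in $x_j$
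and $y_j$ gives the first equation in (\ref{eqn:F}), and $\varphi$ belongs to
$\bigoplus_i \mathcal{F}_i$. By (\ref{eqn:first}), differentiation in $t$ now gives
\[
-\sum_j \varphi_{p_j}(\mu_j(t))+\lambda(J(t))=0 \qquad (t \in \C^{12n}).
\]
As $L_q$ is surjective, $\varphi=0$ and $\lambda=0$. This proves the claim.

The map $(R,J)$ commutes with complex conjugation. By the implicit function theorem,
the equation $(R,J)=(0,\theta)$ has a real solution at distance $O(|\theta|)$ from the
base parameter. For this solution (1) holds on any bounded neighborhood $\mathcal{N}$
of $A$ that avoids the disks $\Delta_j$. Since $R=0$, the map $b$ permutes the points
$P_j^{\pm}$. Since $\theta$ is admissible, Lemma \ref{lem:sigma} gives the rest of (2).
\end{proof}

\section{Automorphisms Approximating Two Flows} \label{sec:flow}

In this section we choose the jet so as to control two automorphisms near the point $o$.
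For small $\eps>0$ we use the real chart $w \in \C^2$ given by
\[
(x,y)=(x(o),y(o))+\eps w.
\]
On the surfaces of Proposition \ref{prop:close}, it is defined on a ball whose radius
tends to infinity as $\eps \to 0$. All estimates below are uniform on compact subsets
of $\C^2$. By Cauchy's inequalities they also hold for derivatives.

\begin{proposition} \label{prop:flow}
Let $\xi_1,\xi_2$ be polynomial vector fields on $\C^2$ of degree at most $2$ with real
coefficients. For every small $\eps>0$, one of the surfaces $X$ in Proposition
\ref{prop:close} has real automorphisms $F_1,F_2$ such that
\[
F_i(w)=w+\eps^2\xi_i(w)+O(\eps^3) \qquad (i=1,2).
\]
\end{proposition}

\begin{proof}
For each edge $e$, take real polynomials $u_e$ and $v_e$ in one variable of degrees at
most $2$ and $1$, to be specified later. Let $(a_e,c_e)$ be the coordinates of $g_eo$,
and write $x=a_e+\eps\hat{x}$ and $y=c_e+\eps\hat{y}$ near this point.
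The numbers $a_e$ are distinct and lie outside $A_0$, and $c_e \neq 0$.
So there is a real admissible jet $\theta$ given by
\[
\gamma \equiv -\frac{\eps^2v_e(\hat{x})}{2c_e}, \qquad
\alpha \equiv c_e^2\gamma+\eps^3u_e(\hat{x}) \pmod{(x-a_e)^M}.
\]
As polynomials in $x-a_e$, the right-hand sides have coefficients $O(\eps)$.
Hence $\theta=O(\eps)$, and Proposition \ref{prop:close} applies.
Since $\alpha,\gamma=O(\eps)$ on $\mathcal{N}$ and $M \ge 3$, both congruences hold as
equalities up to $O(\eps^4)$ when $\hat{x}$ is bounded. The map $\tau$ adds
$(\alpha-\gamma y^2)/(1+\gamma y)$ to $y$, and therefore
\[
\tau(\hat{x},\hat{y})=\bigl(\hat{x},\
\hat{y}+\eps^2(u_e(\hat{x})+v_e(\hat{x})\hat{y})+O(\eps^3)\bigr).
\]

Put $\tau^g:=g^{-1}\tau g$. Let $\ell_e:=d(x \circ g_e)_o$ and
$m_e:=d(y \circ g_e)_o$, viewed as linear forms in $w$, and let $\partial_e$ be the
constant vector field with $\ell_e(\partial_e)=0$ and $m_e(\partial_e)=1$.
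The map $g_e$ sends $w$ to $(\hat{x},\hat{y})=(\ell_e(w),m_e(w))+O(\eps)$. Hence
\begin{equation} \label{eqn:tau}
\tau^{g_e}=\id+\eps^2\chi_e+O(\eps^3), \qquad
\chi_e:=\bigl(u_e(\ell_e)+v_e(\ell_e)m_e\bigr)\partial_e.
\end{equation}
Since $\sigma^2=\id$, we have $\tau^{sg}=(\tau^g)^{-1}$. So the same formula holds for
$sg_e$ with $-\chi_e$ in place of $\chi_e$.

The element $\rho:=sb$ is the quarter turn $(z_1,z_2,z_3) \mapsto (z_3,z_2,-z_1)$.
As $\sigma b=\rho\tau^b$, we have
\[
F_1:=(\sigma b)^4=\tau^{b\rho^3}\,\tau^{b\rho^2}\,\tau^{b\rho}\,\tau^{b}.
\]
The elements $b\rho^i$ correspond to the four edges of the face $z_2=1$.
If $k:=\mathrm{diag}(1,-1,-1) \in G$, the elements $b\rho^ik$ correspond to the four
edges of the opposite face. Write $k$ as a word in $s,b$, and let $\omega$ be the same
word in $\sigma,b$. Then $\omega=k\omega'$, where $\omega'$ is a product of maps
$\tau^g$ and so equals $\id+O(\eps^2)$. We put
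\[
F_2:=\omega^{-1}F_1\omega=(\omega')^{-1}\,
\tau^{b\rho^3k}\,\tau^{b\rho^2k}\,\tau^{b\rho k}\,\tau^{bk}\,\omega'.
\]
Both $F_1$ and $F_2$ are real automorphisms of $X$. By (\ref{eqn:tau}),
\[
F_i=\id+\eps^2\sum_e \pm\chi_e+O(\eps^3),
\]
where $e$ runs over the edges of the first face for $i=1$ and of the second for $i=2$.

The two faces have no common edge. So it remains to show that the fields $\chi_e$
attached to four distinct edges span all real vector fields of degree at most $2$.
This is a case of the decomposition into shears and overshears of
Anders\'en--Lempert \cite{AL}, and we check it directly.
The four forms $\ell_e$ are pairwise independent by Proposition \ref{prop:coord} (2).
The fields $m_e\partial_e$ and $\ell_em_e\partial_e$ have divergences $1$ and $\ell_e$,
which span the polynomials of degree at most $1$.
For $r=0,1,2$, the field $\ell_e^r\partial_e$ is a nonzero multiple of the Hamiltonian
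field of $\ell_e^{r+1}$, and these four powers span the binary forms of degree $r+1$.
Thus we obtain all divergences and all divergence-free fields, as required.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
Put $\zeta=w_1+iw_2$ and $\zeta'=w_1-iw_2$, and label the points of $\R^2$ by the value
of $\zeta$. With $\kappa=1+i$, let
\[
\xi_1:=\kappa(1-\zeta^2)\partial_\zeta+\bar{\kappa}(1-\zeta'^2)\partial_{\zeta'},
\]
and let $\xi_2$ be the image of $\xi_1$ under the rotation
$(\zeta,\zeta') \mapsto (i\zeta,-i\zeta')$. These are quadratic vector fields with real
coefficients in $w$. We consider their flows on $\C^2$ in real time.

The point $1$ is a sink of $\xi_1$, with eigenvalues $-2\kappa$ and $-2\bar{\kappa}$, and
the point $-1$ is a sink of $-\xi_1$. The trajectories of $\xi_1$ through $0$ and $\pm i$
are $\zeta=\tanh(\kappa t)$ and $\zeta=\tanh(\kappa t \pm i\pi/4)$. They have no pole for
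real $t$, and they tend to $1$ as $t \to +\infty$ and to $-1$ as $t \to -\infty$.
The rotated statements hold for $\xi_2$. Basins of sinks are open in $\C^2$.
So we can choose disjoint closed balls centered at $0,\pm 1,\pm i$ such that, for each of
the fields $\pm\xi_1,\pm\xi_2$, the basin of its sink $c \in \{\pm 1,\pm i\}$ contains
the four balls not centered at $-c$.

The flow converges to the constant map $c$ locally uniformly on the basin.
Hence for large $T$, the maps $\exp(\pm T\xi_1)$ and $\exp(\pm T\xi_2)$ satisfy condition
(1) of Definition \ref{def:schottky} with $\|Df\| \le 1/4$. We choose $T$ so that
$e^{-2\kappa T} \notin \R$. Then they also satisfy condition (2).

Take $X,F_1,F_2$ from Proposition \ref{prop:flow}, and put $f_i:=F_i^N$ with
$N=\lfloor T/\eps^2 \rfloor$. We have $F_i^{\pm 1}=\id \pm \eps^2\xi_i+O(\eps^3)$.
By the convergence of Euler's method, $f_i^{\pm 1}$ tends to $\exp(\pm T\xi_i)$ as
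$\eps \to 0$, together with its derivative, uniformly on compact subsets of the domain of
that flow map. So $(f_1,f_2)$ is a Schottky pair for small $\eps$.
Since $\Aut(X)^0$ is trivial, Proposition \ref{prop:schottky} yields both theorems.
\end{proof}

\begin{remark} \label{rem:form}
No nonzero meromorphic section of $K_X^{\otimes r}$, $r \ge 1$, is preserved by $\Gamma$
up to constant factors. Indeed, its divisor would be invariant and hence disjoint from
$\Lambda$. The Jacobian of $f_1$ would then have the same modulus at all fixed points in
$\Lambda$, whereas $\Lambda$ contains both a sink and a source of $f_1$.
In particular, $\Gamma$ preserves no anticanonical curve, unlike the automorphisms
constructed in \cite{B, M, U}.
\end{remark}

\section{Proof of Proposition \ref{prop:coord}} \label{sec:pp1}

We start from the pencil of lines preserved by $s$ and bend it.
Consider the affine coordinates
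\[
x_0:=\frac{z_3}{z_1-z_2+z_3}, \qquad y:=\frac{z_1+z_2}{z_1-z_2+z_3},
\]
in which $s(x_0,y)=(x_0,-y)$. If $g \in G$ satisfies $y^2 \circ g=y^2$, then $g$
preserves the zero line and the polar line of $y$. Being orthogonal, it preserves the
axes spanned by $(1,1,0)$ and $(1,-1,1)$. The stabilizer of the first axis has order $4$
and is generated by $s$ and $\mathrm{diag}(-1,-1,1)$, and the latter element moves the
second axis. Hence $g \in \{1,s\}$, and the $12$ functions $y^2 \circ g_e$ are distinct.
Choose a real point $p$ whose orbit lies in this affine chart, and at which these
functions take distinct nonzero values.

For a real polynomial $\phi$, put $x:=x_0+\phi(y^2)$. Then $(x,y)$ is again a system of
coordinates on the affine chart, and $s(x,y)=(x,-y)$. We may prescribe $\phi$ and $\phi'$
freely at the $12$ numbers $y(g_ep)^2$. We choose the values of $\phi$ so that the numbers
$x(g_ep)$ are distinct, which gives (1) at $p$. Since
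\[
dx=dx_0+2y\phi'(y^2)\,dy,
\]
the lines $E_e:=\C\,d(x \circ g_e)_p \subset T_p^*\PP^2$ can be chosen independently among
all real lines, with one exception for each $e$. We take them pairwise distinct, which
gives (2) at $p$.

To obtain (3), fix an edge $e_1$ with endpoints $v,v'$. Consider the assignments of
values in $E_e$ to the eleven other edges that satisfy the cycle condition at the six
vertices other than $v,v'$. At each of these vertices the three lines are distinct.
So the value on one edge determines the other two, and either all three values vanish or
none does. The six vertices span a connected graph, which meets each of the eleven edges.
Therefore the assignments form a space of dimension at most one, and a nonzero assignment
vanishes on no edge.

If a nonzero assignment exists, the sum of its values on the two edges leaving $v$ is a
nonzero covector. The line spanned by this covector does not depend on $E_{e_1}$.
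Moving $E_{e_1}$ slightly if necessary, we may assume that the two lines differ.
Then the cycle condition at $v$ cannot be met. So in every case, a cycle as in (3)
vanishes on the eleven edges, and hence also on $e_1$.

Thus (1), (2) and (3) hold at $p$. Condition (3) expresses the injectivity of a matrix
whose entries are regular functions of $p$ where (1) holds. So the three conditions
define a nonempty Zariski open set, which is clearly $G$-invariant. \qed

\section{Proof of Proposition \ref{prop:onto}} \label{sec:pp2}

The idea is that the spare parameters of any $n-1$ orbits suffice to solve the equations
of the remaining orbit. We need two lemmas. The first adapts the classical argument that
bounds the space of abelian relations of a planar web (see \cite{PP}).

\begin{lemma} \label{lem:web}
Let $V$ be a finite-dimensional vector space of functions of the form
$h=\alpha(x)-\gamma(x)y^2$ with $\alpha,\gamma \in \C(x)$. If $\dim V>528$, then the map
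\[
V \to \C^{12}, \qquad h \mapsto (h(g_ep))_e
\]
is surjective for all $p$ in a nonempty Zariski open subset of $U$.
\end{lemma}

\begin{proof}
We first note a fact about binary forms. Let $\ell_1,\dots,\ell_{12}$ be pairwise
independent linear forms in two variables, let $m_1,\dots,m_{12}$ be linear forms, and
let $N \ge 22$. Then
\begin{equation} \label{eqn:hermite}
\sum_e \ell_e^Nm_e=0 \quad \Longrightarrow \quad m_1=\dots=m_{12}=0.
\end{equation}
Indeed, up to a constant factor, $\ell_e^Nm_e$ pairs with a form of degree $N+1$ on the
dual plane by taking its derivative at the point $\ell_e$ in the direction $m_e$.
By Hermite interpolation, a binary form of degree at least $23$ can have arbitrary
differentials at $12$ pairwise independent points. This proves (\ref{eqn:hermite}).
Multiplying by a linear form, we see also that the powers $\ell_e^N$ are linearly
independent.

Suppose that the lemma fails. Then there are a nonempty set $\mathcal{E}$ of edges and
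nonzero rational functions $c_e$, $e \in \mathcal{E}$, such that
\begin{equation} \label{eqn:rel}
\sum_{e \in \mathcal{E}} c_e \cdot (h \circ g_e)=0 \qquad (h \in V).
\end{equation}
Choose $p \in U$ at which all $c_e$ are regular and nonzero, and such that no $\alpha$ or
$\gamma$ occurring in $V$ has a pole at any $x(g_ep)$.
Since $\dim V>2 \cdot 12 \cdot 22$, there is a nonzero $h \in V$ for which $\alpha$ and
$\gamma$ vanish to order at least $22$ at every $x(g_ep)$.
Let $N \ge 22$ be the least of their orders of vanishing at the points $x(g_ep)$ with
$e \in \mathcal{E}$. It is finite because $h \neq 0$. Near $p$ we can write
\[
c_e \cdot (h \circ g_e)=\bigl(x \circ g_e-x(g_ep)\bigr)^Nk_e \qquad (e \in \mathcal{E})
\]
with $k_e$ holomorphic. The forms $\ell_e:=d(x \circ g_e)_p$ are pairwise independent by
Proposition \ref{prop:coord} (2). The terms of degree $N$ in the Taylor expansion of
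(\ref{eqn:rel}) give $\sum k_e(p)\ell_e^N=0$, so all $k_e(p)$ vanish.
The terms of degree $N+1$ then give $\sum \ell_e^N(dk_e)_p=0$, so all $(dk_e)_p$ vanish
by (\ref{eqn:hermite}).

Now restrict $k_e$ to the curve $x \circ g_e=x(g_ep)$, on which $y \circ g_e$ is a local
coordinate. The restriction is $c_e \cdot (a_e-a_e'(y \circ g_e)^2)$, where $a_e,a_e'$ are
the $N$-th Taylor coefficients of $\alpha,\gamma$ at $x(g_ep)$. It has a multiple zero at
$p$, where $c_e \neq 0$ and $y \circ g_e \neq 0$. This forces $a_e=a_e'=0$ for every
$e \in \mathcal{E}$, contrary to the choice of $N$.
\end{proof}

\begin{lemma} \label{lem:jet}
If $n \ge \dim \mathcal{J}$, then the last component $\C^{12n} \to \mathcal{J}$ of $L_q$
is surjective for all $q$ in a nonempty Zariski open subset of $\mathcal{C}_n$.
\end{lemma}

\begin{proof}
A point $p_j$ with coordinates $(a,c)$ contributes the jet of
$\bigl(c/(x-a),\ c^{-1}/(x-a)\bigr)$ to the image. Suppose that a linear form
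$(\lambda_1,\lambda_2)$ on $\mathcal{J}$ kills these jets for all $(a,c)$ in a nonempty
Zariski open set. Then
\[
c^2\lambda_1\Bigl(\frac{1}{x-a}\Bigr)+\lambda_2\Bigl(\frac{1}{x-a}\Bigr)=0
\]
identically, so $\lambda_1$ and $\lambda_2$ kill $1/(x-a)$ for all $a \notin A$.
Any $\deg W$ of these functions form a basis of $\C[x]/(W)$, because a nontrivial linear
combination of them has a nonzero numerator of degree less than $\deg W$.
Hence $\lambda_1=\lambda_2=0$, and the jets span $\mathcal{J}$.
It follows that the jets contributed by $\dim \mathcal{J}$ general points form a basis.
It suffices to take one point $p_j$ from each orbit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:onto}]
Take $n \ge \dim \mathcal{J}$ with $2(n-1)-\dim \mathcal{J}>528$.
For $q \in \mathcal{C}_n$, let $q^{(i)} \in \mathcal{C}_{n-1}$ be obtained by omitting
$q_i$, and put $V_i:=\ker L_{q^{(i)}}$. Then
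\[
\dim V_i \ge 12(n-1)-10(n-1)-\dim \mathcal{J}>528.
\]
The map $t \mapsto h_t:=\alpha-\gamma y^2$ given by (\ref{eqn:ag}) is injective, since the
poles $x_j$ are distinct. Let $\mathcal{D}_i$ be the set of $q \in \mathcal{C}_n$ for which
\begin{equation} \label{eqn:eval}
V_i \to \C^{12}, \qquad t \mapsto (h_t(g_eq_i))_e
\end{equation}
is surjective. This set is constructible, as it is defined by conditions on the ranks of
matrices with regular entries. By Lemma \ref{lem:web}, it is Zariski dense in every fiber
of the projection $q \mapsto q^{(i)}$. Hence it contains a nonempty Zariski open subset of
$\mathcal{C}_n$. So a general $q$ lies in all the sets $\mathcal{D}_i$ and satisfies the
conclusion of Lemma \ref{lem:jet}. We show that $L_q$ is surjective for such $q$.

Let $(\varphi,\lambda) \in \bigl(\bigoplus_i \mathcal{F}_i\bigr) \oplus \mathcal{J}^*$ kill
the image of $L_q$. Fix $i$, and extend $t \in V_i$ by setting $t_j=0$ for
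$p_j \in Gq_i$. This does not change $\alpha$ and $\gamma$. Hence all components of
$L_q(t)$ other than the $i$-th vanish, while $\mu_j(t)=h_t(p_j)\partial_y$ for
$p_j \in Gq_i$. We obtain
\[
\sum_{p_j \in Gq_i} h_t(p_j)\,\varphi_{p_j}(\partial_y)=0 \qquad (t \in V_i).
\]
As (\ref{eqn:eval}) is surjective, $\varphi_{p_j}$ is a multiple of $dx$ for every
$p_j \in Gq_i$. The same is true of $\varphi_{sp_j}$ by (\ref{eqn:F}).
So the cycle $\psi(g)=(g^*\varphi)_{q_i}$ satisfies
$\psi(g) \in \C\,d(x \circ g)_{q_i}$ for all $g$, and it vanishes by Proposition
\ref{prop:coord} (3). Since $i$ is arbitrary, $\varphi=0$.
Lemma \ref{lem:jet} then gives $\lambda=0$, and $L_q$ is surjective.
\end{proof}

\begin{thebibliography}{CD2}
\bibitem[AL]{AL} E. Anders\'en and L. Lempert,
{\it On the group of holomorphic automorphisms of $\C^n$},
Invent. Math. {\bf 110} (1992), 371--388.
\bibitem[BK]{BK} E. Bedford and K. Kim,
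{\it Dynamics of rational surface automorphisms: rotation domains},
Amer. J. Math. {\bf 134} (2012), 379--405.
\bibitem[B]{B} J. Blanc,
{\it On the inertia group of elliptic curves in the Cremona group of the plane},
Michigan Math. J. {\bf 56} (2008), 315--330.
\bibitem[C]{C} S. Cantat,
{\it Dynamics of automorphisms of compact complex surfaces},
in Frontiers in Complex Dynamics, Princeton Univ. Press, 2014, 463--514.
\bibitem[CD1]{CD1} S. Cantat and R. Dujardin,
{\it Random dynamics on real and complex projective surfaces},
J. Reine Angew. Math. {\bf 802} (2023), 1--76.
\bibitem[CD2]{CD2} S. Cantat and R. Dujardin,
{\it Dynamics of automorphism groups of projective surfaces: classification, examples
and outlook}, preprint, 2023.
\bibitem[CF]{CF} S. Cantat and C. Favre,
{\it Sym\'etries birationnelles des surfaces feuillet\'ees},
J. Reine Angew. Math. {\bf 561} (2003), 199--235.
\bibitem[Cao]{Cao} J. Cao,
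{\it Dynamics on projective K3 surfaces: Herman rings}, arXiv:2609.38013.
\bibitem[F]{F} H. Furstenberg,
{\it Stiffness of group actions},
in Lie Groups and Ergodic Theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998, 105--117.
\bibitem[G]{G} M. H. Gizatullin,
{\it Rational $G$-surfaces},
Izv. Akad. Nauk SSSR Ser. Mat. {\bf 44} (1980), 110--144.
\bibitem[L]{L} J. Lesieutre,
{\it Tri-Coble surfaces and their automorphisms},
J. Mod. Dyn. {\bf 17} (2021), 267--284.
\bibitem[M]{M} C. T. McMullen,
{\it Dynamics on blowups of the projective plane},
Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 105} (2007), 49--89.
\bibitem[PP]{PP} J. V. Pereira and L. Pirio,
{\it An Invitation to Web Geometry}, IMPA Monographs 2, Springer, 2015.
\bibitem[RR]{RR} J. Rebelo and R. Roeder,
{\it Dynamics of groups of automorphisms of character varieties and Fatou/Julia
decomposition for Painlev\'e 6}, Indiana Univ. Math. J. {\bf 73} (2024).
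\bibitem[U]{U} T. Uehara,
{\it Siegel disks on rational surfaces}, arXiv:1512.02071.
\end{thebibliography}
\end{document}
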